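\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{question}[subsection]{Question}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\car}[1]{\Vert #1 \Vert_{\mathcal{C}}}

\begin{document}

\title[The idempotent problem on the polydisc]{On the idempotent problem for the Hardy space of the polydisc}
\author{Claude}
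\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E \subseteq \N^n$. Then $1_E$ is a Fourier multiplier of the Hardy space $H^1(\D^n)$ if and only if there is a $K$ with the following property. For each $N \in \N^n$ one can name $K$ subgroups of $\Z^n$ such that, on every box $x + [-N,N]$ with $x \geq KN$, the function $1_E$ is a signed sum of at most $K$ cosets of these subgroups.

This classifies the complemented rotation-invariant subspaces of $H^1(\D^n)$. The case $n = 1$ was settled by Klemes, and the problem was open for every $n \geq 2$.

The main analytic ingredient is a multi-parameter $L^1$ form of Stein's inequality for averages over closed subgroups of the torus.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

For which sets $E$ is it a bounded operation to delete from a Fourier series all the terms with frequencies outside $E$? For $L^1$ of a compact abelian group the answer is the idempotent theorem of Cohen \cite{cohen}, proved earlier for the circle by Helson \cite{helson}: the function $1_E$ must be a finite sum of \emph{signed cosets}, that is, of functions $\pm 1_{a + \Lambda}$ with $\Lambda$ a subgroup.

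This paper concerns the same problem for Hardy spaces. Write $\N = \{0,1,2,\dots\}$, $\T = \R/\Z$ and $e(t) = e^{2\pi i t}$. The space $H^1(\D^n)$ is the closed span in $L^1(\T^n)$ of the characters $e(x \cdot \theta)$ with $x \in \N^n$. A function $m$ on $\N^n$ is a \emph{multiplier} if
\[ T_m f(\theta) := \sum_{x \in \N^n} m(x) \widehat{f}(x) e(x \cdot \theta) \]
extends from polynomials to a bounded operator on $H^1(\D^n)$.

\begin{question}\label{q1}
For which $E \subseteq \N^n$ is $1_E$ a multiplier of $H^1(\D^n)$?
\end{question}

By Rudin's averaging argument \cite{rudin-proj}, this is the same as asking which closed rotation-invariant subspaces of $H^1(\D^n)$ are complemented.

When $n = 1$, Paley's inequality shows that lacunary sets have this property. Pe{\l}czy\'nski conjectured, and Klemes \cite{klemes} proved, that every example is a finite Boolean combination of lacunary sets, finite sets and arithmetic progressions. For $n = 2$, Rzeszut and Wojciechowski \cite{RW} found examples which do not come from the one-dimensional theory. Rzeszut \cite{rzeszut} found more in 2025, and recorded that the case $n = 2$ of Question \ref{q1} was still open. For general $n$, the idempotent multipliers of norm one were determined by Brevig, Ortega-Cerd\`a and Seip \cite{BOS}.

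We answer Question \ref{q1} for all $n$. Inequalities between vectors are meant coordinatewise, and for $N \in \N^n$ we write
\[ B(N) := \{k \in \Z^n : -N \leq k \leq N\}. \]

\begin{theorem}\label{mainthm1}
A function $m : \N^n \rightarrow \Z$ is a multiplier of $H^1(\D^n)$ if and only if there is a positive integer $K$ with the following property. For every $N \in \N^n$ there is a collection $\mathcal{F}_N$ of at most $K$ subgroups of $\Z^n$ such that, for every $x \geq KN$, the function $m$ agrees on $x + B(N)$ with a sum of at most $K$ signed cosets of members of $\mathcal{F}_N$.
\end{theorem}

The cosets may vary freely with $x$, but the subgroups must come from a bounded list depending only on the shape of the box. This restriction cannot be dropped. The set $\{(y,2^j y) : y \geq 1,\, j \geq 0\}$ meets each dyadic rectangle in at most one coset, yet we will see in \S\ref{sec6} that it does not give a multiplier.

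The sufficiency of the condition rests on an inequality which may be of independent interest. For a subgroup $\Lambda \leq \Z^n$, let $\E_\Lambda$ denote averaging over the cosets of the annihilator $\Lambda^{\perp} \leq \T^n$. This is the operator with symbol $1_\Lambda$. We define the part of $\Lambda$ \emph{visible} in $B(N)$ to be
\[ \Lambda[N] := \Lambda \cap \operatorname{span}_{\R}(\Lambda \cap B(N)), \]
and for $Q \in \N^n$ we abbreviate $\Lambda[(2^{Q_1} - 1, \dots, 2^{Q_n} - 1)]$ to $\Lambda^Q$.

\begin{definition}
A finite indexed collection of pairs $(s_b, \Lambda_b)$, with $s_b \in \N^n$ and $\Lambda_b \leq \Z^n$, is a \emph{$K$-system} if for every $Q \in \N^n$ the set
\[ \cS_Q := \{ \Lambda_b^Q : s_b \geq Q \} \]
has at most $K$ elements.
\end{definition}

\begin{theorem}\label{mainthm2}
Let $(s_b,\Lambda_b)$ be a $K$-system. Suppose that $v_b$ is a trigonometric polynomial of degree at most $C 2^{s_{b,i}}$ in the $i$th variable, for each $i$. Then
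\[ \Big\Vert \Big( \sum_b (\E_{\Lambda_b} |v_b|)^2 \Big)^{1/2} \Big\Vert_1 \ll_{C,K,n} \Big\Vert \Big( \sum_b |v_b|^2 \Big)^{1/2} \Big\Vert_1 . \]
\end{theorem}

This resembles Stein's inequality for conditional expectations, which is false in $L^1$ in general. One-parameter inequalities of this kind are the main tool in \cite{RW} and \cite{rzeszut}. With several parameters there is a further obstacle: as Carleson showed \cite{carleson}, conditions tested on boxes are usually too weak, and one has to test on all open sets. We overcome this by an induction on the rank of the subgroups.

As an illustration of Theorem \ref{mainthm1}, we determine exactly when the construction of Rzeszut and Wojciechowski succeeds.

\begin{theorem}\label{mainthm3}
Let $(d_j)$ be a lacunary sequence of positive integers, let $(q_j)$ be any sequence of positive integers, and let
\[ E = \bigcup_j \{ x \in \N^2 : x_1 + x_2 = d_j, \; q_j \mid x_1 \}. \]
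Then $1_E$ is a multiplier of $H^1(\D^2)$ if and only if the number of distinct values $q_j$ with $q_j \leq t \leq d_j$ is bounded independently of $t$.
\end{theorem}

The case in which $q_j \mid q_{j+1}$ for all $j$ was settled in \cite{RW}. Without divisibility, it was shown in \cite{rzeszut} that it suffices to have $d_j \ll q_{j+a}$ for some fixed $a$.

In \S\ref{sec2} and \S\ref{sec3} we extract the arithmetic structure of a multiplier, and \S\ref{sec4} contains the analytic preparations. Theorems \ref{mainthm1} and \ref{mainthm2} are proved in \S\ref{sec5}, and Theorem \ref{mainthm3} in \S\ref{sec6}. We use Cohen's theorem but not that of Klemes. The argument of \S\ref{sec3} relies on compactness, so it gives no explicit bound for $K$ in terms of $\Vert T_m \Vert$.

Implied constants may always depend on $n$. We will often use the following immediate consequences of the definition of $\Lambda[N]$. The groups $\Lambda$ and $\Lambda[N]$ agree on $B(N)$, and they are equal if they have the same rank. Furthermore
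\begin{equation}\label{eq1.1}
\Lambda[N'][N] = \Lambda[N] \quad (N \leq N'), \qquad \Big(\bigcap_j \Lambda_j\Big)[N] = \Big(\bigcap_j \Lambda_j[N]\Big)[N].
\end{equation}

\section{The testing argument, and a bound for the number of subgroups}\label{sec2}

In this section we show why a multiplier can involve only boundedly many subgroups at each scale. All the information we need comes from testing $T_m$ on modulations of a single kernel. It is recorded in the following notion.

\begin{definition}
A collection $\mathcal{A}$ of functions is \emph{$M$-controlled on $B(N)$} if there is one probability measure $\nu$ on $\T^n$ such that every $\phi \in \mathcal{A}$ can be written as
\[ \phi(k) = \int e(k \cdot \theta) f(\theta) \, d\nu(\theta) \qquad (k \in B(N)) \]
with $\Vert f \Vert_{L^2(\nu)} \leq M$.
\end{definition}

For a polynomial $p$ with spectrum in $B(N)$, put $\langle p, \phi \rangle := \sum_k \widehat{p}(k) \phi(k)$. By the Riesz representation theorem, the condition on $\phi$ says precisely that $|\langle p,\phi \rangle| \leq M \Vert p \Vert_{L^2(\nu)}$ for all such $p$. It implies that $|\phi| \leq M$ on $B(N)$, and that
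\begin{equation}\label{eq2.1}
\sum_j |\langle p_j, \phi_j \rangle|^2 \leq M^2 \sup_\theta \sum_j |p_j(\theta)|^2
\end{equation}
for all finite sequences of such polynomials $p_j$ and of functions $\phi_j \in \mathcal{A}$.

Conversely, \eqref{eq2.1} implies that $\mathcal{A}$ is $M$-controlled, by Pietsch's argument \cite{pietsch}. Indeed the functions $\sum_j (M^2 |p_j|^2 - |\langle p_j,\phi_j \rangle|^2)$ then form a convex cone in $C(\T^n,\R)$ which misses the open cone of strictly negative functions. The Hahn--Banach theorem supplies a probability measure $\nu$ against which they all have non-negative integral.

We write $m_x(k) := m(x + k)$.

\begin{lemma}\label{lem2.2}
Let $m$ be a multiplier and let $N \in \N^n$. Then $\{m_x : x \geq 2N\}$ is $3^n \Vert T_m \Vert$-controlled on $B(N)$.
\end{lemma}

\begin{proof}
Let $V$ be a product of de la Vall\'ee Poussin kernels, so that $\widehat{V} = 1$ on $B(N)$, $\widehat{V} = 0$ outside $B(2N)$ and $\Vert V \Vert_1 \leq 3^n$. Given points $x_j \geq 2N$, put
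\[ \sigma_j(\theta) := \sum_{k \in B(2N)} \widehat{V}(k) m(x_j + k) e(k \cdot \theta). \]
Let $\lambda_j \geq 0$, and let $\gamma_j$ be independent standard complex Gaussians. The operator $T_m$ sends $V \sum_j \gamma_j \lambda_j e(x_j \cdot \theta)$ to $\sum_j \gamma_j \lambda_j e(x_j \cdot \theta) \sigma_j$. Taking expected $L^1$ norms, as in the Marcinkiewicz--Zygmund theorem, we get
\[ \Big\Vert \Big( \sum_j \lambda_j^2 |\sigma_j|^2 \Big)^{1/2} \Big\Vert_1 \leq 3^n \Vert T_m \Vert \Big( \sum_j \lambda_j^2 \Big)^{1/2}. \]
Now $\langle p_j, m_{x_j} \rangle = \int p_j(-\theta) \sigma_j(\theta) \, d\theta$. Choosing $\lambda_j = |\langle p_j, m_{x_j} \rangle|$ and applying the Cauchy--Schwarz inequality in $j$ gives \eqref{eq2.1}.
\end{proof}

\begin{lemma}\label{lem2.3}
Let $\mathcal{A}$ be a collection of integer-valued functions which is $M$-controlled on $B(N)$. Then the collection of all functions $F(\phi_1,\dots,\phi_L)$, with $\phi_l \in \mathcal{A}$ and $F : \Z^L \rightarrow \{0,1\}$, is $O_{L,M}(1)$-controlled on $B(N)$.
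\end{lemma}

\begin{proof}
If $\phi$ and $\phi'$ are represented by $f \, d\nu$ and $f' \, d\nu'$, then
\begin{align*}
|\langle p, \phi\phi' \rangle| &= \Big| \iint p(\theta + \theta') f(\theta) f'(\theta') \, d\nu(\theta) \, d\nu'(\theta') \Big| \\
&\leq \Vert f \Vert_{L^2(\nu)} \Vert f' \Vert_{L^2(\nu')} \Vert p \Vert_{L^2(\nu \ast \nu')}.
\end{align*}
Hence the products of $j$ members of $\mathcal{A}$ are $M^j$-controlled by the convolution power $\nu^{\ast j}$, where $\nu^{\ast 0} = \delta_0$. On $\Z^L \cap [-M,M]^L$, each $F$ agrees with a polynomial whose degree and coefficients are $O_{L,M}(1)$. We may therefore use the average of the first $O_{L,M}(1)$ convolution powers.
\end{proof}

A one-dimensional relative of the next lemma, for a chain of subgroups, underlies the proof of necessity in \cite{RW}.

\begin{lemma}\label{lem2.4}
For each $M$ there is a positive integer $C = C(M,n)$ with the following property. If $\mathcal{L}$ is a collection of subgroups of $\Z^n$ whose characteristic functions are $M$-controlled on $B(CN)$, then there are at most $C$ distinct groups $\Lambda[N]$ with $\Lambda \in \mathcal{L}$.
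\end{lemma}

\begin{proof}
Fix an integer $s > 4M^2$, and put $D := 2s$ and $R := nD$. We will take $C \geq sR^{n+1}$. By considering ranks, each $\Lambda$ satisfies $\Lambda[N'] = \Lambda[RN']$ for at least one of the values $N' = N, RN, \dots, R^n N$. Since $\Lambda[N']$ determines $\Lambda[N]$, it is enough to fix $N'$ and to count the groups $\Lambda[N']$ arising from such $\Lambda$.

Note that $\Lambda[N']$ is generated by its elements in $B(nN')$. To see this, choose a basis for its real span from $\Lambda \cap B(N')$, and reduce any element into the fundamental parallelepiped of that basis.

Call two subgroups \emph{close} if each contains $D!$ times the other. A subgroup of $\Z^n$ is close to only $O_D(1)$ others. It therefore suffices to rule out the existence of $\Lambda_1,\dots,\Lambda_s$ as above with no two of the $\Lambda_i[N']$ close.

Suppose that they exist. Each pair of indices may be named $i,j$ in such a way that some $k \in \Lambda_i \cap B(nN')$ has $D!\,k \notin \Lambda_j[N']$. None of $k, 2k, \dots, Dk$ then lies in $\Lambda_j$, because $\Lambda_j \cap B(RN') \subseteq \Lambda_j[N']$. Define
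\[ u_{ij}(\theta) := \Big| \frac{1}{D} \sum_{l = 0}^{D-1} e(lk \cdot \theta) \Big|^2, \qquad u_{ji} := 1 - u_{ij}. \]
These functions take values in $[0,1]$. We have $u_{ij} = 1$ on $\Lambda_i^\perp$, whilst $u_{ji}$ has mean $1 - 1/D$ on $\Lambda_j^\perp$. Thus $p_i := \prod_{j \neq i} u_{ij}$ has mean at least $1 - s/D = 1/2$ on $\Lambda_i^\perp$. In other words $\langle p_i, 1_{\Lambda_i} \rangle \geq 1/2$.

On the other hand, $p_i(\theta)$ is the probability that player $i$ wins every game of a tournament in which, independently, $i$ beats $j$ with probability $u_{ij}(\theta)$. Hence $\sum_i p_i^2 \leq \sum_i p_i \leq 1$. The spectrum of $p_i$ lies in $B(sRN') \subseteq B(CN)$, so \eqref{eq2.1} gives $s/4 \leq M^2$. This contradicts the choice of $s$.
\end{proof}

\section{A local idempotent theorem}\label{sec3}

We use Cohen's theorem \cite{cohen} in the following form (see also \cite[Chapter 3]{rudin-book}). If $G$ is a discrete abelian group, and $\phi : G \rightarrow \Z$ is the Fourier transform of a finite measure on the dual group, then $\phi$ is a finite sum of signed cosets.

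To make use of Lemma \ref{lem2.3}, we need to know that the subgroups can be recovered from $\phi$. Statements of this kind are familiar in the theory of the coset ring, but we include a proof.

\begin{lemma}\label{lem3.1}
Let $\phi$ be a finite sum of signed cosets in an abelian group $G$. Then it can be written as such a sum in which every subgroup $H$ satisfies
\begin{equation}\label{eq3.1}
1_H(k) = F(\phi(k + k_1), \dots, \phi(k + k_t))
\end{equation}
for all $k$, with some $k_1,\dots,k_t \in G$ and some $F : \Z^t \rightarrow \{0,1\}$.
\end{lemma}

\begin{proof}
Let $\mathcal{R}$ be the set of integer-valued functions of finitely many translates of $\phi$. Collecting commensurable subgroups together, we may write $\phi = \psi_1 + \dots + \psi_s$. Here $\psi_j \neq 0$ is invariant under a subgroup $H_j$, its support $S_j$ is a finite union of cosets of $H_j$, and no two of the $H_j$ are commensurable. Choose the numbering so that $H_1$ is maximal up to commensurability. Then $H_1 \cap H_j$ has infinite index in $H_1$ for every $j > 1$.

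By B.~H.~Neumann's lemma \cite{neumann}, no group is covered by finitely many cosets of subgroups of infinite index. We may therefore choose $k_1,\dots,k_{2s} \in H_1$ in turn so that $k_l - k_{l'} \notin S_j - S_j$ whenever $l \neq l'$ and $j > 1$. For any $k$ and any $j > 1$, at most one of the points $k + k_l$ then lies in $S_j$. Consequently $\psi_1(k)$ is the majority value of the numbers $\phi(k + k_l)$, and $\psi_1 \in \mathcal{R}$. Repeating the argument with $\phi - \psi_1$, we find that every $\psi_j$ lies in $\mathcal{R}$.

Let $H'_j \supseteq H_j$ be the group of periods of $\psi_j$, so that $\psi_j$ is a finite sum of signed cosets of $H'_j$. Let $a$ range over representatives of the cosets of $H_j$ in $S_j$. If $\psi_j(k + a) = \psi_j(a)$ for each $a$, then translation by $k$ permutes these finitely many cosets, and $k \in H'_j$. The converse is clear, and so $1_{H'_j} \in \mathcal{R}$.
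\end{proof}

We now transfer these facts to boxes, uniformly in the side lengths.

\begin{proposition}\label{prop3.2}
For each $M$ there is a positive integer $L = L(M,n)$ with the following property. Suppose that $\phi : B(LN) \rightarrow \Z$ is the restriction of the Fourier transform of a measure on $\T^n$ of norm at most $M$. Then $\phi$ agrees on $B(N)$ with a sum of at most $L$ signed cosets. Moreover, each subgroup in this sum satisfies an identity \eqref{eq3.1} for all $k \in B(N)$, with $t \leq L$ and $k_1,\dots,k_t \in B((L-1)N)$.
\end{proposition}

\begin{proof}
Suppose that for each $L$ there is a counterexample $(N_L,\phi_L)$. Fix a non-principal ultrafilter on the positive integers. Limits, and the words ``almost all'', will refer to it. Let $G$ be the group of sequences $k = (k_L)$ in $\Z^n$ such that, for some $C$, we have $k_L \in B(CN_L)$ for almost all $L$. Two sequences are identified if they agree for almost all $L$. Define $\phi : G \rightarrow \Z$ by $\phi(k) := \lim \phi_L(k_L)$.

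Given finitely many $k_j \in G$ and $c_j \in \mathbb{C}$, for almost all $L$ there is $\theta_L \in \T^n$ with
\[ \Big| \sum_j c_j \phi_L(k_{j,L}) \Big| \leq M \Big| \sum_j c_j e(k_{j,L} \cdot \theta_L) \Big|. \]
The map $k \mapsto \lim e(k_L \cdot \theta_L)$ is a character of $G$. Hence $|\sum c_j \phi(k_j)| \leq M \sup_{\chi} |\sum c_j \chi(k_j)|$, the supremum being over all characters. By the Bochner--Eberlein criterion \cite[Theorem 1.9.1]{rudin-book}, this means that $\phi$ is the Fourier transform of a finite measure. Cohen's theorem now gives
\begin{equation}\label{eq3.2}
\phi = \sum_{j = 1}^s \pm 1_{a_j + H_j},
\end{equation}
and we may assume that the $H_j$ are as in Lemma \ref{lem3.1}.

Fix one of these subgroups $H$, together with its identity \eqref{eq3.1}. For almost all $L$ we may define
\[ D_L := \{ k \in B(8nN_L) : F(\phi_L(k + k_{1,L}), \dots, \phi_L(k + k_{t,L})) = 1 \}. \]
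A sequence $k_L \in B(8nN_L)$ represents an element of $H$ if and only if $k_L \in D_L$ for almost all $L$. Since $H$ is a group, it follows that for almost all $L$ we have $0 \in D_L$ and
\begin{equation}\label{eq3.3}
k \pm k' \in D_L \quad \text{whenever } k,k' \in D_L \cap B(4nN_L).
\end{equation}
Let $\Lambda_L \leq \Z^n$ be the group generated by $D_L \cap B(2N_L)$.

We claim that $\Lambda_L$ and $D_L$ agree on $B(2N_L)$. Here we use Steinitz's lemma \cite{GS}: vectors of norm at most $1$ in a normed space of dimension at most $n$, with sum zero, can be ordered so that all partial sums have norm at most $n$. Suppose that $k \in B(2N_L)$ is a sum of elements $v_1,\dots,v_u$ of the symmetric set $D_L \cap B(2N_L)$. Apply the lemma to $v_1,\dots,v_u,-k$, and then rotate the order cyclically so that $-k$ comes last. This gives an ordering of the $v_i$ whose partial sums all lie in $B(4nN_L)$. By \eqref{eq3.3} and induction they all lie in $D_L$. In particular $k \in D_L$, which proves the claim.

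Do this for each $H_j$, obtaining groups $\Lambda_{j,L}$. Discard from \eqref{eq3.2} those cosets which contain no sequence with terms in $B(N_L)$, and for the others choose the representative so that $a_{j,L} \in B(N_L)$. Then for almost all $L$ we have
\[ \phi_L = \sum_j \pm 1_{a_{j,L} + \Lambda_{j,L}} \quad \text{on } B(N_L), \]
since otherwise a sequence of exceptional points would violate \eqref{eq3.2}. Each $\Lambda_{j,L}$ satisfies the required identity, by the claim and the definition of $D_L$. Thus $(N_L,\phi_L)$ fails to be a counterexample for some large $L$.
\end{proof}

Putting together what we have so far, we obtain local representations of $m$ which are consistent across all scales.

\begin{proposition}\label{prop3.3}
Let $m : \N^n \rightarrow \Z$, and let $M$ be a positive integer. Suppose that $\{m_x : x \geq MN\}$ is $M$-controlled on $B(N)$ for every $N \in \N^n$. Then there are a positive integer $K = K(M,n)$ and, for each $x \in \N^n$, a collection $\mathcal{L}_x$ of at most $K$ subgroups of $\Z^n$, such that
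\begin{enumerate}
\item[\textup{(i)}] on the box $\{y : |y_i - x_i| \leq x_i/K \text{ for all } i\}$, the function $m$ is a sum of at most $K$ signed cosets of members of $\mathcal{L}_x$;
\item[\textup{(ii)}] for each $N \in \N^n$, the set $\{\Lambda[N] : \Lambda \in \mathcal{L}_x, \; x \geq KN\}$ has at most $K$ elements.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $L$ from Proposition \ref{prop3.2}, and let $M'$ be the resulting constant in Lemma \ref{lem2.3}. Take $C = C(M',n)$ from Lemma \ref{lem2.4}, and put $K := 2MLC$.

Given $x$, let $N_x := \lfloor x/2ML \rfloor$, with the integer part taken coordinatewise. Since $x \geq MLN_x$, Proposition \ref{prop3.2} applies to $m_x$ on $B(LN_x)$. Let $\mathcal{L}_x$ be the set of subgroups it provides. Then (i) holds.

Now suppose that $x \geq KN$, so that $N_x \geq CN$, and let $\Lambda \in \mathcal{L}_x$. On $B(CN)$, the function $1_\Lambda$ is a function of at most $L$ translates $m_{x + k_l}$, and
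\[ x + k_l \geq (2ML - L)N_x \geq MCN. \]
By the hypothesis and Lemma \ref{lem2.3}, the collection of all these functions $1_\Lambda$ is $M'$-controlled on $B(CN)$. Lemma \ref{lem2.4} gives (ii).
\end{proof}

\section{Properties of Carleson families}\label{sec4}

The framework of this section is the product theory of Chang \cite{chang} and of Chang and Fefferman \cite{CF}. We set it up in a translation-invariant way, so that it is compatible with the operators $\E_\Lambda$. The first three lemmas are variants of standard facts.

Functions on $\T^n$ will be bounded and Borel, and are regarded as periodic functions on $\R^n$. For $Q \in \N^n$ put
\[ U_Q := \prod_i [-2^{-Q_i}, 2^{-Q_i}], \qquad \kappa_Q \ast f(\theta) := \int_{\R^n} \kappa(t) f(\theta - 2^{-Q}t) \, dt, \]
where $2^{-Q}t = (2^{-Q_i}t_i)_i$. Let $\cM$ be the composition of the uncentred Hardy--Littlewood maximal operators in the $n$ variables. It is bounded on $L^2$, and by the Fefferman--Stein inequality \cite{FS} it is also bounded on $L^2(\ell^4)$.

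A \emph{family} is a finite collection $h = (h_b)$ of functions in which each index $b$ carries a \emph{scale} $s_b \in \N^n$. We say that a function $w$ \emph{covers} a non-negative family $(g_b)$ if
\begin{equation}\label{eq4.1}
g_b(\theta) \leq w(\theta + t) \quad \text{for all } b, \text{ all } \theta \text{ and all } t \in U_{s_b}.
\end{equation}

\begin{definition}[Carleson norm]
For a non-negative family $h$, let $\car{h}$ be the least $A$ such that $\sum_b \int h_b g_b \leq A \int w$ whenever $w$ covers $(g_b)$.
\end{definition}

By decomposing $g_b$ and $w$ into level sets, it is equivalent to ask that
\[ \sum_b \int_{Y_b} h_b \leq A |\Omega| \quad \text{whenever } Y_b + U_{s_b} \subseteq \Omega \text{ for all } b. \]
The norm is monotone and subadditive, and it is unchanged if several functions of the same scale are replaced by their sum. It is also unchanged if all the $h_b$ are translated by the same amount. From this, and from the inequality $g_b \leq w$, we have
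\begin{equation}\label{eq4.2}
\car{(\E_\Gamma h_b)} \leq \car{h} \leq \Big\Vert \sum_b h_b \Big\Vert_\infty
\end{equation}
for every subgroup $\Gamma \leq \Z^n$.

Fix a Schwartz function $\rho \geq 0$ on $\R^n$ with $\rho(0) > 0$ and with $\widehat{\rho}$ supported in $[-\frac12,\frac12]^n$.

\begin{lemma}\label{lem4.2}
Let $g$ and $h$ be non-negative families.
\begin{enumerate}
\item[\textup{(i)}] Suppose that \eqref{eq4.1} holds with $\delta U_{s_b}$ in place of $U_{s_b}$, and let $\lambda \geq \delta$. Then it holds with $\lambda U_{s_b}$ for a function $w'$ with $\int w' \ll (\lambda/\delta)^{2n} \int w$.
\item[\textup{(ii)}] If $\kappa$ is a Schwartz function, then $\car{(|\kappa|_{s_b} \ast h_b)} \ll_\kappa \car{h}$.
\item[\textup{(iii)}] We have $\car{(\rho_{s_b} \ast h_b)} \asymp \car{h}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The mean of $w^{1/2}$ on $\theta + \lambda U_{s_b}$ is at least $(\delta/\lambda)^n g_b(\theta)^{1/2}$. So in (i) we may take $w' = (\lambda/\delta)^{2n} (\cM w^{1/2})^2$.

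By (i), the family $h_b(\,\cdot - 2^{-s_b}t)$ has norm $O((1 + |t|)^{2n}) \car{h}$. Integrating against $|\kappa(t)|$ gives (ii), and with it the upper bound in (iii).

For the lower bound, suppose that $Y_b + U_{s_b} \subseteq \Omega$, and let $Y'_b$ be the sum of $Y_b$ and the interior of $\frac12 U_{s_b}$. Then $\int_{Y_b} h_b \ll \int_{Y'_b} \rho_{s_b} \ast h_b$ and $Y'_b + \frac12 U_{s_b} \subseteq \Omega$, so we may apply (i).
\end{proof}

The next lemma is a form of the duality between tent spaces \cite{CMS}.

\begin{lemma}\label{lem4.3}
Suppose that $v_b$ has degree at most $C2^{s_{b,i}}$ in the $i$th variable, and that $\sigma := \Vert (\sum_b |v_b|^2)^{1/2} \Vert_1$ is non-zero. Then there are strictly positive functions $g_b$, covered by some $w$, such that
\[ \int w \ll_C \sigma \qquad \text{and} \qquad \sum_b \int \frac{|v_b|^2}{g_b} \ll_C \sigma. \]
In particular, for any real family $(a_b)$,
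\begin{equation}\label{eq4.3}
\sum_b \int |a_b v_b| \ll_C \car{(a_b^2)}^{1/2} \sigma.
\end{equation}
\end{lemma}

\begin{proof}
Write $[f]_b(\theta)$ for the mean of $f$ on $\theta + U_{s_b}$. Peetre's maximal inequality \cite{peetre}, applied in each variable in turn, states that $|v_b(\theta + t)|^{1/2} \ll_C \cM |v_b|^{1/2}(\theta)$ for $t \in U_{s_b}$. Since $\cM$ is bounded on $L^2(\ell^4)$, the function
\[ S := \sigma + \Big( \sum_b [\,|v_b|^2\,]_b \Big)^{1/2} \]
has $\int S \ll_C \sigma$. Take $g_b := [S^{1/2}]_b^2$ and $w := (\cM S^{1/2})^2$. Then $w$ covers $(g_b)$, and $\int w \ll \int S$. Jensen's inequality gives $1/g_b \leq [1/S]_b$, whence
\[ \sum_b \int \frac{|v_b|^2}{g_b} \leq \int \frac{1}{S} \sum_b [\,|v_b|^2\,]_b \leq \int S. \]
The bound \eqref{eq4.3} follows by the Cauchy--Schwarz inequality.
\end{proof}

We now introduce Littlewood--Paley operators. Fix a smooth, real, even function $\psi$ which equals $1$ on $[-\frac12,\frac12]$ and is supported in $(-1,1)$. On $\T$, let $P_q$ be the operator with symbol $\psi(2^{-q}k)$ if $q \geq 0$, and let $P_q = 0$ if $q < 0$. Put $\Delta_q := P_q - P_{q-1}$. The symbol of $P_q$ vanishes for $|k| \geq 2^q$. If $q \geq 1$, then the symbol of $\Delta_q$ also vanishes for $|k| \leq 2^{q-2}$. On $\T^n$ we write $P_Q := P_{Q_1} \otimes \dots \otimes P_{Q_n}$.

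By a \emph{slice} we mean a set
\[ \cQ = \{ Q \in \N^n : Q_i = q_i \text{ for all } i \notin J \}, \]
where $J \subseteq \{1,\dots,n\}$ and the $q_i$ are fixed. For $Q \in \cQ$, let $\Theta_Q$ act as $\Delta_{Q_i}$ in the variables $i \in J$, and as $P_{Q_i - 1}$ in the others. To a family $h$ and a slice $\cQ$ we attach the family
\begin{equation}\label{eq4.4}
a_Q := \Theta_Q \sum_{b : s_b \geq Q} h_b \qquad (Q \in \cQ),
\end{equation}
in which the index $Q$ has scale $Q$. We omit those $Q$ for which the sum is empty.

The following lemma is in the spirit of Journ\'e's product $T(1)$ theorem \cite{journe}, and is proved by the usual expansion into paraproducts.

\begin{lemma}\label{lem4.4}
Let $h$ be a non-negative family with $P_{s_b} h_b = h_b$ for all $b$. Suppose that $\car{(a_Q^2)_{Q \in \cQ}} \leq A$ for every slice $\cQ$. Then $\car{h} \ll A^{1/2}$.
\end{lemma}

\begin{proof}
Let $Y_b + U_{s_b} \subseteq \Omega$. For a large constant $\lambda$, let $f$ be the characteristic function of $\{\cM 1_\Omega \geq \lambda^{-n}\}$. Then $\Vert f \Vert_2^2 \ll |\Omega|$, and $f = 1$ on $Y_b + \lambda U_{s_b}$. Hence $P_{s_b + 2} f \geq \frac12$ on $Y_b$, where $2$ is added to every coordinate of $s_b$. It is therefore enough to show that
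\begin{equation}\label{eq4.5}
\sum_b \int h_b (P_{s_b + 2} f)^2 \ll A^{1/2} \Vert f \Vert_2^2.
\end{equation}

In one variable, put $X_q := \int P_q u \cdot P_{q+2} f \cdot P_{q+2} g$, so that $X_{-1} = 0$. For $q \geq 0$ the difference $X_q - X_{q-1}$ equals
\[ \int \Delta_q u \cdot P_{q+2} f \cdot P_{q+2} g + \int P_{q-1} u \, \big( \Delta_{q+2} f \cdot P_{q+2} g + P_{q+1} f \cdot \Delta_{q+2} g \big). \]
Inspecting spectra, we see that $\Delta_q u$ is orthogonal to $P_{q-3} f \cdot P_{q-3} g$. Likewise $P_{q-1} u$ is orthogonal to both $\Delta_{q+2} f \cdot P_{q-1} g$ and $P_{q-1} f \cdot \Delta_{q+2} g$. Subtracting these terms and summing over $q$, we obtain
\[ X_s = \sum_{\tau = 1}^4 \sum_{q = 0}^s \int \Theta_q^\tau u \cdot R_q^\tau f \cdot S_q^\tau g, \]
where the operators are as follows.
\[ \begin{array}{c|ccc}
\tau & \Theta_q^\tau & R_q^\tau & S_q^\tau \\ \hline
1 & \Delta_q & P_{q+2} - P_{q-3} & P_{q+2} \\
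2 & \Delta_q & P_{q-3} & P_{q+2} - P_{q-3} \\
3 & P_{q-1} & \Delta_{q+2} & P_{q+2} - P_{q-1} \\
4 & P_{q-1} & P_{q+1} - P_{q-1} & \Delta_{q+2}
\end{array} \]
This is an identity between trilinear forms, so we may apply it in each variable. The left-hand side of \eqref{eq4.5} becomes a sum, over $\tau \in \{1,2,3,4\}^n$, of expressions
\[ \sum_{Q \in \N^n} \int a_Q \cdot R_Q f \cdot S_Q f. \]
Here $R_Q$ and $S_Q$ are tensor products of operators from the table. The function $a_Q$ is given by \eqref{eq4.4} with $J = J_1 \cup J_2$, where $J_l := \{i : \tau_i = l\}$.

Fix $\tau$, and write $Q = (Q',Q'',q)$ according to the partition $J_1$, $J_2$, $J^c$ of the variables. Let $R'_{Q',q}$ be $R_Q$ with the factors in the variables $J_2$ removed, and let $S'_{Q'',q}$ be $S_Q$ with the factors in the variables $J_1$ removed. The removed factors are dominated by $\cM$. Applying \eqref{eq4.3} on each slice, we find that our expression is
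\[ \ll A^{1/2} \sum_q \int \Big( \sum_{Q'} (\cM R'_{Q',q} f)^2 \Big)^{1/2} \Big( \sum_{Q''} (\cM S'_{Q'',q} f)^2 \Big)^{1/2}. \]
Every factor remaining in $R'$ or $S'$ is a difference of two operators $P$ at boundedly separated levels. Hence the squares of the symbols of the $R'_{Q',q}$ have bounded sum, and the same holds for the $S'_{Q'',q}$. Now \eqref{eq4.5} follows from the Cauchy--Schwarz inequality, the maximal theorem and Parseval's identity.
\end{proof}

Our last lemma goes in the other direction. With a single class and $\Gamma = \Z^n$, it amounts to the known fact that the balayage of a Carleson measure lies in product BMO. We need the refinement in which one of the two factors on the right is averaged.

\begin{lemma}\label{lem4.5}
Let $h$ be a non-negative family. Suppose that its indices are partitioned into classes $\mathcal{B}_j$, and that $\car{(h_b)_{b \in \mathcal{B}_j}} \leq A$ for each $j$. Fix a slice $\cQ$, and define $a_{Q,j}$ by \eqref{eq4.4} with the sum restricted to $b \in \mathcal{B}_j$. Then for every subgroup $\Gamma \leq \Z^n$,
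\[ \car{(\E_\Gamma (a_{Q,j}^2))_{Q,j}} \ll A \, \car{(\E_\Gamma h_b)_b}. \]
\end{lemma}

\begin{proof}
We may assume that $s_{b,i} \geq q_i$ for all $b$ and all $i \notin J$, since the other indices do not contribute to $a_{Q,j}$.

We first replace $\Theta_Q$ by an operator with a compactly supported kernel. Call a variable $i$ \emph{active} for $Q$ if $i \in J$ and $Q_i \geq 1$. In the $i$th variable put $\ell := 2^{-Q_i - 3}$, and let $\bar{u}(\theta)$ be the mean of $u$ on $[\theta, \theta + \ell]$. Let $\Xi_Q$ act as $u \mapsto \frac12(\bar{u}(\theta) - \bar{u}(\theta + \ell))$ in the active variables, and as $u \mapsto \bar{u}$ in the others.

The symbols of these two operators are fixed smooth functions of $\xi = 2^{-Q_i}k_i$. The first has no zero with $0 < |\xi| \leq 1$, and the second has no zero with $|\xi| \leq 1$. Dividing symbols, we find that $\Theta_Q u = \kappa_Q \ast \Xi_Q u$, where $\kappa$ is one of a fixed finite list of Schwartz functions. Thus $a_{Q,j}^2 \ll |\kappa|_Q \ast \alpha_{Q,j}^2$, where
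\[ \alpha_{Q,j} := \Xi_Q \sum_{b \in \mathcal{B}_j, \, s_b \geq Q} h_b. \]
Since $\E_\Gamma$ commutes with convolutions, Lemma \ref{lem4.2} (ii) allows us to work with $\alpha_{Q,j}$ in place of $a_{Q,j}$.

If $w$ covers $(g_{Q,j})$, then $\E_\Gamma w$ covers $(\E_\Gamma g_{Q,j})$. Passing to level sets, we see that it is enough to prove
\begin{equation}\label{eq4.6}
\sum_{Q,j} \int_{Y_{Q,j}} \alpha_{Q,j}^2 \ll A \, \car{(\E_\Gamma h_b)} \, |\Omega|
\end{equation}
when the sets $Y_{Q,j}$ are $\Gamma^\perp$-invariant and $Y_{Q,j} + U_Q \subseteq \Omega$. Put
\[ Z_b := \bigcup_j \bigcup_{Q \leq s_b} \big( Y_{Q,j} + \tfrac12 \operatorname{int} U_Q \big), \qquad u_b := h_b 1_{Z_b}. \]
The set $Z_b$ is $\Gamma^\perp$-invariant, and $Z_b + \frac12 U_{s_b} \subseteq \Omega$. By Lemma \ref{lem4.2} (i),
\begin{equation}\label{eq4.7}
\sum_b \int u_b = \sum_b \int_{Z_b} \E_\Gamma h_b \ll \car{(\E_\Gamma h_b)} \, |\Omega|.
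\end{equation}
The kernel of $\Xi_Q$ is supported in $\frac14 U_Q$, so replacing $h_b$ by $u_b$ does not alter $\alpha_{Q,j}$ on $Y_{Q,j}$. In view of \eqref{eq4.7}, then, \eqref{eq4.6} will follow if we show for each $j$ that
\begin{equation}\label{eq4.8}
\sum_{Q \in \cQ} \Big\Vert \Xi_Q \sum_{b \in \mathcal{B}_j, \, s_b \geq Q} u_b \Big\Vert_2^2 \ll A \sum_{b \in \mathcal{B}_j} \int u_b.
\end{equation}

For $t \in \T^n$, let $I_Q^t$ be the conditional expectation for the grid of boxes with sides $2^{-Q_i - 3}$ and with a vertex at $t$. For $Q \in \cQ$, let $D_Q^t$ be obtained from $I_Q^t$ by taking the martingale difference in each active variable. Then $|D_Q^t u|$ is constant on each cell of the grid whose sides are doubled in the active variables. Its value there is that of $|\Xi_Q u|$ at the lowest corner of the cell. Hence
\[ \Vert \Xi_Q u \Vert_2^2 = \int_{\T^n} \Vert D_Q^t u \Vert_2^2 \, dt. \]
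For fixed $t$, the $D_Q^t$ with $Q \in \cQ$ are mutually orthogonal projections. Moreover $D_Q^t I_{s_b}^t$ equals $D_Q^t$ if $s_b \geq Q$, and is zero otherwise. The left-hand side of \eqref{eq4.8} is therefore at most
\[ \sup_t \Big\Vert \sum_{b \in \mathcal{B}_j} I_{s_b}^t u_b \Big\Vert_2^2. \]

We bound this by duality. If $f \geq 0$, then the family $((I_{s_b}^t f)^2)$ is covered by a constant multiple of $(\cM f)^2$. So, with all sums over $b \in \mathcal{B}_j$,
\[ \sum \int u_b I_{s_b}^t f \leq \Big( \sum \int u_b \Big)^{1/2} \Big( \sum \int h_b (I_{s_b}^t f)^2 \Big)^{1/2} \ll \Big( A \sum \int u_b \Big)^{1/2} \Vert f \Vert_2. \]
This establishes \eqref{eq4.8}.
\end{proof}

\section{Proofs of the main theorems}\label{sec5}

Let $(s_b,\Lambda_b)$ be a $K$-system. We call a non-negative family $h$ with scales $s_b$ \emph{adapted} to the system if $\E_{\Lambda_b} h_b = h_b$ for all $b$. For such a family we define
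\[ \beta(h) := \sup_{\Gamma \leq \Z^n} \car{(\E_\Gamma h_b)_{b : \Lambda_b \supseteq \Gamma}}. \]
This quantity is easy to estimate in the case of interest. If $h_b = \E_{\Lambda_b} 1_{W_b}$ for disjoint sets $W_b$, then $\E_\Gamma h_b = \E_\Gamma 1_{W_b}$ whenever $\Lambda_b \supseteq \Gamma$, and so $\beta(h) \leq 1$ by \eqref{eq4.2}. The heart of the proof is that $\beta(h)$ controls the whole Carleson norm.

\begin{proposition}\label{prop5.1}
If $h$ is adapted to a $K$-system, then $\car{h} \ll_K \beta(h)$.
\end{proposition}

Here is the idea. Let $A$ be the best constant in this inequality. By Lemma \ref{lem4.4}, we can bound $\car{h}$ by the \emph{square root} of the Carleson norm of $(a_Q^2)$. Each $a_Q$ is a sum of at most $K$ functions, each with spectrum in a member of $\cS_Q$, and their squares again form an adapted family. If $\beta$ were bounded for this new family, we would have $A \ll A^{1/2}$.

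Lemma \ref{lem4.5} gives such a bound only for the pieces of largest rank. For the others it gives $\beta \ll A$, the loss arising because one $\Lambda_b$ may have many different visible parts. However, those pieces are adapted to a system of smaller rank, for which we may assume that the proposition is already known. In both cases the factor $A$ is paid just once.

\begin{proof}[Proof of Proposition \ref{prop5.1}]
We use induction on $r$ to prove the statement, for all $K$, for systems in which every $\Lambda_b$ has rank at most $r$. When $r = 0$ we need only take $\Gamma = \{0\}$. Suppose that $r \geq 1$, fix $K$ and $L$, and let $A$ be the best constant for such systems with all scales in $[0,L]^n$. Implied constants may depend on $K$ but not on $L$. We must show that $A \ll 1$.

By Lemma \ref{lem4.2} (iii), replacing $h_b$ by $\rho_{s_b} \ast h_b$ changes both $\car{h}$ and $\beta(h)$ by at most a constant factor. So it is enough to consider families for which $\beta(h) \leq 1$ and $h_b$ has degree at most $2^{s_{b,i} - 1}$ in the $i$th variable. Then $P_{s_b} h_b = h_b$, and also $h_b = \E_\Gamma h_b$ for $\Gamma = \Lambda_b^{s_b}$. There are at most $K(L+1)^n$ such groups $\Gamma$, and therefore $A$ is finite.

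Fix a slice $\cQ$, and define $a_Q$ by \eqref{eq4.4}. Write $a_Q = a'_Q + a''_Q$, where $a'_Q$ is the contribution of those $b$ for which $\Lambda_b^Q$ has rank $r$.

\medskip\noindent\textit{Claim 1.} If $\Gamma$ has rank less than $r$, then $\car{(\E_\Gamma (a_Q^2))_Q} \ll A$.

By \eqref{eq1.1}, the group $(\Lambda_b \cap \Gamma)^Q$ is determined by $\Lambda_b^Q$. Thus $(s_b, \Lambda_b \cap \Gamma)$ is a $K$-system with all ranks less than $r$. The family $(\E_\Gamma h_b)$ is adapted to it and has $\beta \leq 1$, so the inductive hypothesis gives $\car{(\E_\Gamma h_b)} \ll 1$. Since $\car{h} \leq A$, the claim follows from Lemma \ref{lem4.5} with a single class.

\medskip\noindent\textit{Claim 2.} We have $\car{((a'_Q)^2)_Q} \ll A$.

For a subgroup $\Lambda$ of rank $r$, let $\mathcal{B}_\Lambda := \{b : \Lambda_b = \Lambda\}$, and let $a_{Q,\Lambda}$ be the contribution of this class to $a_Q$. If $\Lambda_b^Q$ has rank $r$, then it equals $\Lambda_b$. Conversely $\Lambda^Q = \Lambda$ for every $\Lambda \in \cS_Q$. Hence
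\[ a'_Q = \sum_{\Lambda \in \cS_Q, \; \operatorname{rank} \Lambda = r} a_{Q,\Lambda}. \]
By \eqref{eq1.1}, the pairs $(Q,\Lambda)$ occurring here form a $K$-system with scales in $[0,L]^n$. The family $(a_{Q,\Lambda}^2)$ is adapted to it.

We check that this family has $\beta \ll 1$. Taking $\Gamma = \Lambda$ in the definition of $\beta(h)$ shows that each class $(h_b)_{b \in \mathcal{B}_\Lambda}$ has Carleson norm at most $1$. Given any $\Gamma$, apply Lemma \ref{lem4.5} to the classes $\mathcal{B}_\Lambda$ with $\Lambda \supseteq \Gamma$. This yields
\[ \car{(\E_\Gamma (a_{Q,\Lambda}^2))_{Q, \, \Lambda \supseteq \Gamma}} \ll \car{(\E_\Gamma h_b)_{b : \Lambda_b \supseteq \Gamma}} \leq 1, \]
as required. By the definition of $A$, we now have $\car{(a_{Q,\Lambda}^2)} \ll A$. The claim follows, since $(a'_Q)^2 \leq K \sum_\Lambda a_{Q,\Lambda}^2$.

\medskip\noindent\textit{Claim 3.} We have $\car{((a''_Q)^2)_Q} \ll A$.

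Let $\cS''_Q$ consist of the members of $\cS_Q$ of rank less than $r$. The spectrum of $\Theta_Q h_b$ lies in $\Lambda_b^Q$, so that of $a''_Q$ lies in the union of the members of $\cS''_Q$. For non-empty $\mathcal{T} \subseteq \cS''_Q$, let $\Gamma_{\mathcal{T}}$ be the intersection of the members of $\mathcal{T}$. By inclusion--exclusion,
\[ a''_Q = \sum_{\mathcal{T}} (-1)^{|\mathcal{T}| - 1} \E_{\Gamma_{\mathcal{T}}} a''_Q, \]
and therefore
\[ (a''_Q)^2 \leq 2^K \sum_{\mathcal{T}} \tilde{h}_{Q,\mathcal{T}}, \qquad \text{where} \quad \tilde{h}_{Q,\mathcal{T}} := \E_{\Gamma_{\mathcal{T}}} \big( (a''_Q)^2 \big). \]

If $Q' \leq Q$, then by \eqref{eq1.1} the group $\Gamma_{\mathcal{T}}^{Q'}$ is determined by the subset $\{\Lambda^{Q'} : \Lambda \in \mathcal{T}\}$ of $\cS_{Q'}$. So the pairs $(Q,\Gamma_{\mathcal{T}})$ form a $2^K$-system with all ranks less than $r$, and $\tilde{h}$ is adapted to it. Since $(a''_Q)^2 \leq 2a_Q^2 + 2(a'_Q)^2$, the first two claims and \eqref{eq4.2} give
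\[ \beta(\tilde{h}) \leq 2^K \sup_{\operatorname{rank} \Gamma < r} \car{(\E_\Gamma ((a''_Q)^2))_Q} \ll A. \]
The inductive hypothesis now gives $\car{\tilde{h}} \ll A$, which proves the claim.

\medskip
Claims 2 and 3 show that $\car{(a_Q^2)} \ll A$ on every slice. By Lemma \ref{lem4.4} we have $\car{h} \ll A^{1/2}$. Taking the supremum over $h$ and over the system gives $A \ll A^{1/2}$. As $A$ is finite, it follows that $A \ll 1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm2}]
We may assume that not all the $v_b$ vanish. Take $\sigma$, $g_b$ and $w$ from Lemma \ref{lem4.3}. Partition $\T^n$ into Borel sets $W_b$ so that $G := \max_b \E_{\Lambda_b} g_b$ equals $\E_{\Lambda_b} g_b$ on $W_b$. The family $h_b := \E_{\Lambda_b} 1_{W_b}$ is adapted, and we saw above that $\beta(h) \leq 1$. By Proposition \ref{prop5.1},
\[ \int G = \sum_b \int h_b g_b \ll_K \int w \ll_C \sigma. \]
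The Cauchy--Schwarz inequality gives $(\E_{\Lambda_b} |v_b|)^2 \leq G \cdot \E_{\Lambda_b}(|v_b|^2/g_b)$. Using it once more,
\[ \Big\Vert \Big( \sum_b (\E_{\Lambda_b} |v_b|)^2 \Big)^{1/2} \Big\Vert_1 \leq \Big( \int G \Big)^{1/2} \Big( \sum_b \int \frac{|v_b|^2}{g_b} \Big)^{1/2} \ll_{C,K} \sigma. \qedhere \]
\end{proof}

To pass from this to $H^1(\D^n)$ we need the standard square function description of its norm. We recall how it follows from Stein's multiplier theorem \cite{stein}. That theorem states that a sequence $\mu$ with $|\mu(y)| \leq C$ and $(1 + y)|\mu(y+1) - \mu(y)| \leq C$ for all $y \in \N$ is a multiplier of $H^1(\D)$ of norm $O(C)$.

Let $\chi$ be smooth and supported in $(-1,1)$, with $\sum_{l \in \Z} \chi(t - l) = 1$. Given a positive integer $K$, put $\chi_l(y) := \chi(5K \log(1 + y) - l)$ for $y \in \N$. Then $\sum_{l \geq 0} \chi_l = 1$. If $\chi_l$ is non-zero at two integers $x$ and $y$, then $|y - x| \leq (1 + x)/2K$, and hence
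\begin{equation}\label{eq5.1}
|y - x| \leq x/K.
\end{equation}
For $l \in \N^n$, let $f_l$ be the image of $f$ under the multiplier $\chi_{l_1} \otimes \dots \otimes \chi_{l_n}$.

\begin{lemma}\label{lem5.2}
For every polynomial $f \in H^1(\D^n)$ we have
\[ \Vert f \Vert_1 \asymp_K \Big\Vert \Big( \sum_l |f_l|^2 \Big)^{1/2} \Big\Vert_1. \]
\end{lemma}

\begin{proof}
By Stein's theorem, the one-variable multipliers $\sum_l c_l \chi_l$ with $|c_l| \leq 1$ have norm $O_K(1)$. Let $\epsilon_l = \epsilon^{(1)}_{l_1} \cdots \epsilon^{(n)}_{l_n}$ be a product of independent random signs. Working in one variable at a time, we get $\Vert \sum_l \epsilon_l f_l \Vert_1 \ll_K \Vert f \Vert_1$. The $n$-fold Khintchine inequality then bounds the square function.

Conversely, fix a residue class $c \in (\Z/3\Z)^n$. The sum $\sum_{l \equiv c} f_l$ is the image of $\sum_{l \equiv c} \epsilon_l f_l$ under the tensor product of the multipliers $\sum_{l \equiv c_i} \epsilon^{(i)}_l (\chi_{l-1} + \chi_l + \chi_{l+1})$. Average over the signs, and sum over $c$.
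\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm1}]
We show that each of the two conditions in the theorem implies the hypothesis of Proposition \ref{prop3.3}, and that the conclusion of that proposition implies both of them.

If $m$ is a multiplier, then the hypothesis holds by Lemma \ref{lem2.2}. Suppose instead that $m$ satisfies the coset condition. We may assume that $\mathcal{F}_N$ is non-empty. Let $\nu$ be the average of the Haar measures of the groups $\Lambda^\perp$ with $\Lambda \in \mathcal{F}_N$. Every signed coset of such a $\Lambda$ is represented by a measure $f \, d\nu$ with $|f| \leq K$. So the hypothesis holds with $M = K^2$.

Now let $K$ and $\mathcal{L}_x$ be as in the conclusion of Proposition \ref{prop3.3}. If a point $a$ lies in the box $x + B(N)$, then $a + \Lambda$ and $a + \Lambda[2N]$ agree on that box. Thus the coset condition holds, with $2K$ in place of $K$ and with
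\[ \mathcal{F}_N := \{ \Lambda[2N] : \Lambda \in \mathcal{L}_x, \; x \geq 2KN \}. \]

It remains to show that $m$ is a multiplier. Let $f \in H^1(\D^n)$ be a polynomial. For each $l$ with $f_l \neq 0$, choose a point $x_l$ in the spectrum of $f_l$. By \eqref{eq5.1} and Proposition \ref{prop3.3} (i), the function $m$ agrees on this spectrum with a sum of at most $K$ signed cosets of members of $\mathcal{L}_{x_l}$. The Fourier projection of $f_l$ onto a coset of $\Lambda$ is bounded pointwise by $\E_\Lambda |f_l|$. Hence
\begin{equation}\label{eq5.2}
|(T_m f)_l|^2 \leq K^2 \sum_{\Lambda \in \mathcal{L}_{x_l}} (\E_\Lambda |f_l|)^2.
\end{equation}

Let $s_{l,i}$ be the largest integer $s$ for which $K(2^s - 1) \leq x_{l,i}$. Then $f_l$ has degree at most $4K 2^{s_{l,i}}$ in the $i$th variable. By Proposition \ref{prop3.3} (ii), the pairs $(s_l,\Lambda)$ with $\Lambda \in \mathcal{L}_{x_l}$ form a $K$-system. Each $l$ occurs in at most $K$ of these pairs. Combining Lemma \ref{lem5.2}, \eqref{eq5.2} and Theorem \ref{mainthm2}, we conclude that
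\[ \Vert T_m f \Vert_1 \ll_K \Big\Vert \Big( \sum_l |f_l|^2 \Big)^{1/2} \Big\Vert_1 \ll_K \Vert f \Vert_1. \qedhere \]
\end{proof}

\noindent\textit{Remark.} The equivalence is uniform: $K$ can be bounded in terms of $n$ and $\Vert T_m \Vert$ alone, and $\Vert T_m \Vert$ in terms of $n$ and $K$ alone.

\section{Examples on the bidisc}\label{sec6}

\begin{proof}[Proof of Theorem \ref{mainthm3}]
Put $\Lambda_j := \Z(q_j,-q_j)$. Then $E$ is the disjoint union of the progressions $((0,d_j) + \Lambda_j) \cap \N^2$. Implied constants may depend on the lacunarity ratio of $(d_j)$.

Suppose first that the stated condition holds. Given $N$, put $t := 2\min(N_1,N_2)$. Let $\mathcal{F}_N$ consist of $\{0\}$ and the groups $\Lambda_j$ with $q_j \leq t \leq d_j$, so that $\mathcal{F}_N$ has bounded size. Let $x \geq 3N$. On $x + B(N)$ the sum of the coordinates is at least $t$, and it varies by at most a factor of two. So this box meets $O(1)$ of the progressions, and each of these has $d_j \geq t$. Those with $q_j > t$ meet it in a single point. Theorem \ref{mainthm1} now shows that $1_E$ is a multiplier.

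Conversely, suppose that $m = 1_E$ is a multiplier. Let $C$ be the constant of Lemma \ref{lem2.4} for $M = 9 \Vert T_m \Vert$, and let $C'$ be sufficiently large in terms of $C$ and the lacunarity ratio. Given a positive integer $t$, put $N := (t,t)$. If $q_j \leq t$ and $d_j \geq C't$, then the $j$th progression has a point $x$ with both coordinates at least $d_j/3$. We have $x \geq 2CN$, and the box $x + B(CN)$ meets no other progression. Thus $m_x = 1_{\Lambda_j}$ on $B(CN)$.

Since $\Lambda_j[N] = \Lambda_j$, Lemmas \ref{lem2.2} and \ref{lem2.4} show that such $j$ account for at most $C$ values of $q_j$. There are only $O(\log C')$ indices with $t \leq d_j < C't$, and the result follows.
\end{proof}

We finish with two examples in which the direction of the progressions varies. The first is the set
\[ E = \{ (y, 2^j y) : y \geq 1, \; j \geq 0 \} \]
mentioned in \S\ref{sec1}. Suppose that $m = 1_E$ were a multiplier. Take $C$ as in the last proof, and put $N := (1,2^C)$. If $x$ lies far enough along the $j$th ray, then $m_x$ agrees on $B(CN)$ with the characteristic function of $\Z(1,2^j)$. For $0 \leq j \leq C$ these are $C + 1$ different groups, each equal to its visible part in $B(N)$. This contradicts Lemmas \ref{lem2.2} and \ref{lem2.4}.

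The second is the doubly infinite array of progressions
\[ E = \bigcup_{i,j \geq 2} E_{ij}, \qquad E_{ij} := \{ (y \cdot i!, \, z \cdot j!) : y,z \geq 1, \; y + z = \min(i,j) \}. \]
Here $E_{ij}$ is the part of a coset of $\Z(i!,-j!)$ lying in the open quadrant, and it is contained in $[i!,(i+1)!) \times [j!,(j+1)!)$. Suppose that a box $x + B(N)$ with $x \geq 3N$ meets $E$. Then it lies in the open quadrant and meets at most four of the sets $E_{ij}$. If it contains two points of $E_{ij}$, then
\[ i! \leq 2N_1 < (i+1)! \qquad \text{and} \qquad j! \leq 2N_2 < (j+1)!, \]
so $i$ and $j$ are determined by $N$. We may therefore take $\mathcal{F}_N$ to consist of $\{0\}$ and at most one other subgroup. By Theorem \ref{mainthm1}, the function $1_E$ is a multiplier of $H^1(\D^2)$.

\end{document}
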